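\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Wb}{\overline W}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\Id}{\mathrm{Id}}
\def\pa{\partial}
\def\na{\nabla}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{The Patlak-Keller-Segel model and volume-preserving\\ mean curvature flow in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the elliptic-parabolic Patlak-Keller-Segel (PKS) model of chemotaxis, a strong enough nonlinear diffusion makes a large population separate into two phases. Jang and Mellet showed, without assuming convergence of the energy, that the interface follows a weak volume-preserving mean curvature flow. Their theorem holds in dimensions $2$ and $3$, for one pressure law, and gives no boundary condition. We prove unconditional convergence in every dimension, for a class of uniformly convex pressure laws, and up to the boundary, where we obtain the varifold form of the right-angle condition. The main tool is an integral version of Modica's inequality. It removes the restriction on the dimension from the compactness theorem of R\"oger and Sch\"atzle, and so it also gives the lower bound in the modified De Giorgi conjecture on the Willmore functional in all dimensions.
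\end{abstract}

\noindent\textbf{Key words.} Chemotaxis, Sharp interface limit, Mean curvature flow, Integral varifolds, Discrepancy.

\smallskip
\noindent\textbf{MSC codes.} 35K57, 49Q20, 53E10, 92C17.

\section{Introduction}

\subsection{The Patlak-Keller-Segel model}
Consider organisms with density $\rho$ that repel each other and are attracted by a chemical with concentration $\phi$, which they produce. If the population is large and relaxes much faster than the chemical, one is led in macroscopic variables to the \emph{elliptic-parabolic PKS system} (see \cite{MR24,JM25}):
\begin{equation}\label{eq:PKS}
\begin{cases}
-\dv(\rho^\eps\na p^\eps)+\dv(\rho^\eps\na\phi^\eps)=0,\qquad p^\eps\in\pa f(\rho^\eps),\qquad \int_\Omega\rho^\eps\,dx=M,\\
\pa_t\phi^\eps-\Delta\phi^\eps=\eps^{-2}(\rho^\eps-\phi^\eps),
\end{cases}
\end{equation}
with no-flux boundary conditions. Throughout the paper $\Omega\subset\R^d$, $d\ge2$, is a bounded connected open set with smooth boundary and outer normal $n$. The convex function $f$ describes the repulsion. Standard choices are the power law $f_m(\rho)=\rho^m/(m-1)$, $\rho\geq0$, and the congestion constraint $f_\infty$, which is $0$ on $[0,1]$. Both are extended by $+\infty$.

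As in \cite{MR24,JM25}, the first equation is solved by selecting the minimizer
\begin{equation}\label{eq:rhophi}
\rho_\phi:=\argmin\left\{\int_\Omega f(\rho)-\rho\phi\,dx\ ;\ \rho\in L^2(\Omega),\ \int_\Omega\rho\,dx=M\right\}.
\end{equation}
The problem studied here is therefore
\begin{equation}\label{eq:phi}
\begin{cases}
\pa_t\phi^\eps-\Delta\phi^\eps=\eps^{-2}(\rho_{\phi^\eps}-\phi^\eps)&\text{in }(0,\infty)\times\Omega,\\
\na\phi^\eps\cdot n=0&\text{on }(0,\infty)\times\pa\Omega,\\
\phi^\eps(0,\cdot)=\phi^\eps_{\rm in}&\text{in }\Omega.
\end{cases}
\end{equation}
As $\eps\to0$, one expects $\phi^\eps$ to approach the characteristic function of a set $E(t)$ that moves by \textbf{volume-preserving mean curvature flow}:
\begin{equation}\label{eq:VPMCF}
V=-\kappa+\Lambda(t)\ \text{ on }\pa E(t)\cap\Omega,\qquad |E(t)|=M,\qquad \pa E(t)\perp\pa\Omega .
\end{equation}
Here $V$ is the outward normal velocity and $\kappa$ is the mean curvature. \emph{Our aim is to derive a weak form of \eqref{eq:VPMCF} in any dimension, assuming only that the initial energy is bounded.}

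\subsection{A non-local Allen-Cahn equation}\label{subsec:AC}
Adding an affine function to $f$ does not change \eqref{eq:rhophi}. We assume that there is a function $g:\R\to(-\infty,+\infty]$, equal to $f$ plus an affine function, such that the following holds with
\[
W(\rho):=g(\rho)-\tfrac12\rho^2,\qquad \omega(s):=\mathrm{dist}(s,\{0,1\}).
\]
\begin{itemize}
\item[(H1)] $g$ is lower semicontinuous and $g(\rho)-A\rho^2$ is convex for some $A>0$.
\item[(H2)] $W(0)=W(1)=0$ and $W\ge c\,\omega^2$ for some $c>0$. Moreover $0<M<|\Omega|$.
\item[(H3)] Each well $i\in\{0,1\}$ is either a \emph{corner}, meaning that $W(\rho)\ge c|\rho-i|$ near $i$, or \emph{smooth}, meaning that $W$ is $C^3$ near $i$.
\end{itemize}
Placing the wells at $0$ and $1$ is only a normalization. Wells at $\rho_-<\rho_+$ are moved there by applying $s\mapsto(s-\rho_-)/(\rho_+-\rho_-)$ to both $\rho$ and $\phi$, which preserves the form of \eqref{eq:rhophi}--\eqref{eq:phi}. The main examples are
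\begin{equation}\label{eq:examples}
f(\rho)=A\rho^2+f_m(\rho),\qquad 0<A<\tfrac12,\quad 2<m\le\infty .
\end{equation}
The case $m=\infty$ is the one treated in \cite{JM25}. There $W=(\frac12-A)\rho(1-\rho)$ on $[0,1]$, and both wells are corners. For $m<\infty$ and a suitable $a>0$, the function $W=\rho\big(\frac{\rho^{m-1}}{m-1}-(\frac12-A)\rho+a\big)$ has a corner at $0$ and a smooth nondegenerate well at $(\frac12-A)^{1/(m-2)}$.

Following \cite{JM25}, we use the Legendre transform $g^*$ of $g$ to define
\[
R:={g^*}',\qquad \Wb(s):=\tfrac12s^2-g^*(s)=\min_\rho\left\{W(\rho)+\tfrac12(\rho-s)^2\right\}.
\]

\begin{proposition}\label{prop:AC}
Assume (H1)--(H3).
\begin{itemize}
\item[(i)] $R$ is nondecreasing and Lipschitz. For $i\in\{0,1\}$, it is $C^2$ near $i$ and $R(i)=i$. If $i$ is a corner, $R$ is constant near $i$. If $i$ is smooth, $0<R'(i)<1$.
\item[(ii)] There are $c,C>0$ and $s_0\in(0,\frac14]$ such that
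\begin{equation}\label{eq:W}
\begin{gathered}
\Wb\in C^1(\R),\qquad c\,\omega^2\le\Wb\le C\omega^2,\qquad|\Wb'|\le C\omega,\\
(s-i)\Wb'(s)\ge c(s-i)^2\quad\text{for }|s-i|\le s_0,\ i\in\{0,1\}.
\end{gathered}
\end{equation}
\item[(iii)] For $\phi\in L^2(\Omega)$, problem \eqref{eq:rhophi} has a unique solution. It is $\rho_\phi=R(\phi+\ell)$, where $\ell\in\R$ solves $\int_\Omega R(\phi+\ell)\,dx=M$. The map $\phi\mapsto\rho_\phi$ is Lipschitz in $L^2(\Omega)$.
\end{itemize}
\end{proposition}

The proof is in Appendix \ref{app:AC}. When $\ell$ is not unique we take the solution of least absolute value. Since $\Wb'(s)=s-R(s)$, equation \eqref{eq:phi} becomes a forced Allen-Cahn equation:
\begin{equation}\label{eq:ACN}
\eps\pa_t\phi^\eps=\eps\Delta\phi^\eps-\eps^{-1}\Wb'(\phi^\eps)+G^\eps,\qquad G^\eps:=\eps^{-1}\big(R(\phi^\eps+\ell^\eps(t))-R(\phi^\eps)\big).
\end{equation}

\subsection{The convergence results of \cite{MR24} and \cite{JM25}}
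Mellet and Rozowski \cite{MR24} derived \eqref{eq:VPMCF} under the hypothesis that the time-integrated energy converges to the time-integrated perimeter. Jang and Mellet \cite{JM25} removed this hypothesis for $d=2,3$ and $f=A\rho^2+f_\infty$, without the angle condition. They proved that
\begin{equation}\label{eq:G}
\sup_\eps\frac1\eps\int_0^T\!\!\int_\Omega|G^\eps|^2\,dx\,dt<\infty
\end{equation}
and then applied the theory of Mugnai and R\"oger \cite{MR08,MR11}.

There are two obstacles to going further. The first is that \cite{MR08,MR11} rest on a theorem of R\"oger and Sch\"atzle \cite{RS06}, which is an interior result in dimensions $2$ and $3$. We prove that theorem in all dimensions and up to the boundary (Theorem \ref{thm:static}). The second is that, if a well $i$ is smooth, $G^\eps$ is close to $R'(i)\ell^\eps/\eps$ in the whole phase $i$, so that \eqref{eq:G} cannot be expected. We deal with this by a change of unknown that follows the displacement of the wells (Proposition \ref{prop:w}).

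\section{Preliminaries and main results}

\subsection{Well-posedness}
The energy of \eqref{eq:phi} is
\[
\mathscr J_\eps(\phi):=\int_\Omega j_\eps(\phi)\,dx,\qquad j_\eps(\phi):=\frac1\eps\Big(W(\rho_\phi)+\frac12(\rho_\phi-\phi)^2\Big)+\frac\eps2|\na\phi|^2 .
\]
The next statement is standard (compare \cite{MR24}); see Appendix \ref{app:AC}.

\begin{proposition}\label{prop:wp}
Assume (H1)--(H3). For $\phi^\eps_{\rm in}\in H^1(\Omega)$, problem \eqref{eq:phi} has a unique solution that belongs to $H^1(0,T;L^2(\Omega))\cap L^2(0,T;H^2(\Omega))$ for all $T$. It satisfies
\begin{equation}\label{eq:diss}
\mathscr J_\eps(\phi^\eps(t))+\int_0^tD^\eps(s)\,ds=\mathscr J_\eps(\phi^\eps_{\rm in}),\qquad D^\eps:=\int_\Omega\eps|\pa_t\phi^\eps|^2\,dx .
\end{equation}
\end{proposition}

\subsection{Basic definitions}
We refer to \cite{S83} for geometric measure theory. A Radon measure $\mu$ is \emph{$(d-1)$-rectifiable} if $\mu=\Theta\,\Hd\lfloor\Sigma$ with $\Sigma$ countably $(d-1)$-rectifiable. It is \emph{$(d-1)$-integral} if, in addition, the multiplicity $\Theta$ is integer valued. We write $T_x\mu$ for the approximate tangent plane, $N(x)$ for a unit normal to it, and $\dv_{T_x\mu}Z=(\Id-N\otimes N):DZ$. For a set $E$ of finite perimeter in $\Omega$, $\pa^*E\subset\Omega$ is the reduced boundary and $\nu$ is the inner unit normal.

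Let $\mathcal T:=\{Z\in C^1(\Ob;\R^d)\,;\,Z\cdot n=0\text{ on }\pa\Omega\}$. We will use the identity
\begin{equation}\label{eq:mc}
\int_{\Ob}\dv_{T_x\mu}Z\,d\mu=-\int_{\Ob}h\cdot Z\,d\mu .
\end{equation}
If it holds for all $Z\in C^1_c(\Omega;\R^d)$, then $h$ is the \emph{generalized mean curvature vector} of $\mu$ in $\Omega$. If it holds for all $Z\in\mathcal T$, we say moreover that $\mu$ \emph{meets $\pa\Omega$ orthogonally}. For a smooth hypersurface in $\Omega$ with boundary on $\pa\Omega$, this says exactly that its conormal is $n$.

The following is the notion of \cite{MR08}, extended to test functions that do not vanish on $\pa\Omega$.

\begin{defn}[$L^2$-flow up to the boundary]\label{def:flow}
Let $(\mu_t)_{t\ge0}$ be Radon measures on $\Ob$, let $d\mu=d\mu_t\,dt$, and let $v,h$ be vector fields that are square integrable with respect to $\mu$ on $(0,T)\times\Ob$ for all $T$. We call $(\mu_t)$ an $L^2$-flow up to the boundary, with velocity $v$ and mean curvature $h$, if:
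\begin{itemize}
\item[(a)] for a.e.\ $t$, $\mu_t$ is $(d-1)$-integral and satisfies \eqref{eq:mc} with $h(t,\cdot)$ for all $Z\in\mathcal T$;
\item[(b)] $v\perp T_x\mu_t$ holds $\mu$-a.e., and for all $T>0$ and $\eta\in C^1_c((0,T)\times\Ob)$,
\begin{equation}\label{eq:flow}
\left|\int(\pa_t\eta+v\cdot\na\eta)\,d\mu\right|\le C_T\|\eta\|_{L^\infty}.
\end{equation}
\end{itemize}
\end{defn}

\subsection{Main results}
To a function $u$ we associate the energy density, the discrepancy and the diffuse curvature
\[
e_\eps(u):=\frac\eps2|\na u|^2+\frac{\Wb(u)}\eps,\qquad \xi_\eps(u):=\frac\eps2|\na u|^2-\frac{\Wb(u)}\eps,\qquad q_\eps(u):=\eps\Delta u-\frac{\Wb'(u)}\eps .
\]
We also set
\[
\gamma:=\int_0^1\sqrt{2\Wb},\qquad F(s):=\frac1\gamma\int_0^s\chi_{[0,1]}\sqrt{2\Wb},\qquad \mu^\eps_t:=\frac1\gamma e_\eps(\phi^\eps(t))\,dx,\qquad\Lambda^\eps:=\frac{\ell^\eps}{\gamma\eps}.
\]

\begin{theorem}\label{thm:main}
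Let $d\ge2$ and assume (H1)--(H3). Let $\phi^\eps$ solve \eqref{eq:phi} with data $\phi^\eps_{\rm in}\in H^1(\Omega)$ such that $\sup_\eps\mathscr J_\eps(\phi^\eps_{\rm in})<\infty$. Along a subsequence $\eps\to0$, the following holds for all $T>0$.
\begin{itemize}
\item[(A)] There are sets $E(t)\subset\Omega$, $t\geq 0$, of uniformly bounded perimeter, with $|E(t)|=M$, such that:
\begin{itemize}
\item[(A.i)] $\phi^0:=\chi_{E(t)}$ belongs to $C^{0,1/2}([0,T];L^1(\Omega))\cap BV((0,T)\times\Omega)$.
\item[(A.ii)] $\rho_{\phi^\eps}\to\phi^0$ in $C([0,T];L^1(\Omega))$. In $C^{0,s}([0,T];L^1(\Omega))$, we have $F(\phi^\eps)\to\phi^0$ for $s<\frac12$ and $\phi^\eps\to\phi^0$ for $s<\frac14$.
\end{itemize}
\item[(B)] There are Radon measures $(\mu_t)_{t\ge0}$ on $\Ob$ such that:
\begin{itemize}
\item[(B.i)] $\mu^\eps_t\,dt\to\mu:=\mu_t\,dt$ on $[0,T]\times\Ob$, and $\mu^\eps_t\to\mu_t$ on $\Ob$ for a.e.\ $t$ (for every $t$ if both wells are corners).
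\item[(B.ii)] $\|\na\chi_{E(t)}\|\le\mu_t$ for every $t$.
\item[(B.iii)] For a.e.\ $t$, $\mu_t$ is $(d-1)$-integral on $\Ob$. Its multiplicity $\Theta(t,\cdot)$ is odd on $\pa^*E(t)$ and even on $\Omega\setminus\pa^*E(t)$, $\mu_t$-a.e.
\end{itemize}
\item[(C)] $\Lambda^\eps\rightharpoonup\Lambda$ in $L^2(0,T)$, and $(\mu_t)$ is an $L^2$-flow up to the boundary. In particular $\mu_t$ meets $\pa\Omega$ orthogonally for a.e.\ $t$. The velocity and the mean curvature satisfy:
\begin{itemize}
\item[(C.i)] $\mu$-almost everywhere,
\[
v=h-\frac{\Lambda}{\Theta}\,\nu\ \text{ on }\pa^*E(t),\qquad v=h\ \text{ on }\Omega\setminus\pa^*E(t),\qquad v=h=0\ \text{ on }\pa\Omega .
\]
\item[(C.ii)] For all $\eta\in C^1_c((0,T)\times\Ob)$,
\[
\int_0^T\!\!\int_{E(t)}\pa_t\eta\,dx\,dt=\int_0^T\!\!\int_{\pa^*E(t)}\eta\,v\cdot\nu\,d\Hd dt .
\]
\item[(C.iii)] For a.e.\ $s<t$,
\[
\mu_t(\Ob)+\int_s^t\!\!\int_{\Ob}|v|^2\,d\mu\le\mu_s(\Ob).
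\]
This also holds for $s=0$, with right-hand side $\gamma^{-1}\liminf\mathscr J_\eps(\phi^\eps_{\rm in})$.
\end{itemize}
\end{itemize}
\end{theorem}

Some comments are in order.
\begin{itemize}
\item[(i)] Compared with \cite[Theorem 1]{JM25}, the dimension is arbitrary, smooth wells are allowed, and both integrality and the first variation formula hold up to $\pa\Omega$. The domain need not be convex. No pointwise bound is imposed on the data or on their discrepancy.
\item[(ii)] As in \cite{JM25}, we do not exclude $\Theta>1$. Nor do we exclude that $\mu_t$ charges $\pa\Omega$. Pure power laws ($A=0$ in \eqref{eq:examples}) violate (H1) and are not covered.
\item[(iii)] In \cite{JM25} the range $s<\frac12$ is stated for $\phi^\eps$ itself, but the argument there gives it for $F(\phi^\eps)$. For $\phi^\eps$ the exponent $\frac14$ cannot be exceeded up to $t=0$. Indeed, $m=\int_\Omega\phi^\eps$ solves $\eps^2m'=M-m$, and $m(0)=M+\sqrt\eps$ is compatible with bounded energy.
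\end{itemize}

The core of the paper is a time-independent result. It has two versions:
\begin{itemize}
\item[(N)] the functions satisfy $\na u\cdot n=0$ on $\pa\Omega$, and we set $\Omega^*:=\Ob$;
\item[(I)] no boundary condition is imposed, and we set $\Omega^*:=\Omega$.
\end{itemize}

\begin{theorem}\label{thm:static}
Let $d\ge2$ and let $\Wb$ be any potential satisfying \eqref{eq:W}. In case (N) or (I), let $u^\eps\in H^2(\Omega)$ be a sequence, $\eps\to0$, with
\begin{equation}\label{eq:hyp}
\sup_\eps\int_\Omega e_\eps(u^\eps)+\frac1\eps q_\eps(u^\eps)^2\,dx<\infty ,
\end{equation}
and assume that $\gamma^{-1}e_\eps(u^\eps)\,dx\to\mu$ as Radon measures on $\Omega^*$. Then:
\begin{itemize}
\item[(a)] $\mu$ is $(d-1)$-integral. If $u^\eps\to\chi_E$ in $L^1(\Omega)$, the multiplicity is odd on $\pa^*E$ and even on $\Omega\setminus\pa^*E$, $\mu$-a.e.
\item[(b)] $\xi_\eps(u^\eps)\to0$ in $L^1_{loc}(\Omega^*)$, and $\gamma^{-1}\eps\na u^\eps\otimes\na u^\eps\,dx\to N\otimes N\,\mu$ on $\Omega^*$.
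\item[(c)] There is $h\in L^2(\mu;\R^d)$ such that \eqref{eq:mc} holds for all $Z\in\mathcal T$ with compact support in $\Omega^*$, and
\[
\int|h|^2\,d\mu\le\liminf_{\eps\to0}\frac1{\gamma\eps}\int_\Omega q_\eps(u^\eps)^2\,dx .
\]
\end{itemize}
\end{theorem}

Only case (N) is needed for Theorem \ref{thm:main}. Case (I) is used in Appendix \ref{app:DG} for the modified De Giorgi conjecture. The estimate that makes the dimension irrelevant is the following one, proved in Section \ref{subsec:disc}.

\begin{proposition}\label{prop:disc}
Under the assumptions of Theorem \ref{thm:static}, for every compact set $\mathcal K\subset\Omega^*$ and all $\eps\le\frac12$,
\[
\int_{\mathcal K}\big(\xi_\eps(u^\eps)\big)_+\,dx\le C\eps|\log\eps| .
\]
\end{proposition}

\subsection{A brief review of the literature}
Ilmanen \cite{I93} proved that the Allen-Cahn equation converges to a Brakke flow, and Tonegawa \cite{To03} proved that the limit is integral. Critical points were studied by Hutchinson and Tonegawa \cite{HT00}. Neumann conditions are treated in \cite{MT15,K19} for the flow and in \cite{LPS24} for critical points. These works hold in all dimensions. They rely on pointwise upper bounds for the discrepancy, obtained by the maximum principle in the spirit of Modica \cite{M85}.

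Under the integral bound \eqref{eq:hyp} no such pointwise bound is available. Chen \cite{C96} showed that the positive part of the discrepancy still tends to zero in $L^1$. R\"oger and Sch\"atzle \cite{RS06} made his argument quantitative for $d=2,3$, and proved case (I) of Theorem \ref{thm:static} in these dimensions for the quartic potential. In higher dimensions, Nguyen and Wang \cite{NW23} obtained integrality when the diffuse mean curvature is bounded in $L^p$ with $p>d-1$. To our knowledge, the case of \eqref{eq:hyp} with $d\ge4$ had remained open.

For the volume-preserving flow, Takasao constructed $L^2$-flows on the torus. He used Golovaty's equation for $d=2,3$ \cite{T17}, and an equation with a specially designed, penalized multiplier in all dimensions \cite{T23}. In \eqref{eq:phi} the multiplier is dictated by the model and cannot be chosen. Other regimes of the PKS system lead to Hele-Shaw flows; see \cite{M23,R25}.

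Several steps below adapt known ideas. Section \ref{subsec:sep} and Lemma \ref{lem:Lambda} follow \cite{MR24,JM25}, and the passage from time slices to an $L^2$-flow follows \cite{MR08,MR11}. In Section \ref{sec:static}, the function $P$ is Modica's, and the selection of good points by Besicovitch's theorem comes from Allard's compactness theory \cite{A72}. Reading off the negative discrepancy from a monotonicity formula goes back to \cite{I93}. For integrality we use Allard's strong constancy lemma \cite{A86,DDG18} and one-dimensional slices; see \cite{DRP25,LPS26} for related short proofs in the case of stable critical points. The new ingredients are Lemma \ref{lem:Modica}, its use in Lemma \ref{lem:density}, and Proposition \ref{prop:w}.

\section{Proof of Theorem \ref{thm:main}}
In this section we take Theorem \ref{thm:static} for granted. We fix $T>0$; a diagonal argument then gives one subsequence for all $T$. Constants may depend on $T$ but not on $\eps$ or $t$, and $\eps$ is small. We write $\rho^\eps=\rho_{\phi^\eps}$.

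\subsection{Phase separation}\label{subsec:sep}
Since $e_\eps\le j_\eps$, the identity \eqref{eq:diss} gives, for all $t$,
\begin{equation}\label{eq:basic}
\int_\Omega e_\eps(\phi^\eps)\,dx\le C,\qquad\|\omega(\phi^\eps)\|_{L^2(\Omega)}+\|\rho^\eps-\phi^\eps\|_{L^2(\Omega)}\le C\sqrt\eps,\qquad\int_0^\infty D^\eps\,dt\le C .
\end{equation}
For any $u$ we have $|\na F(u)|\le\gamma^{-1}e_\eps(u)$, and the Cauchy-Schwarz inequality gives $\|\pa_tF(\phi^\eps)\|_{L^1(\Omega)}^2\le CD^\eps$. So $F(\phi^\eps)$ is bounded in $BV(\Omega)$ uniformly in $t$, and it is bounded in $C^{0,1/2}([0,T];L^1(\Omega))$. By the Arzel\`a-Ascoli theorem and interpolation, a subsequence converges in $C^{0,s}([0,T];L^1(\Omega))$, $s<\frac12$, to a function $\phi^0$ with the regularity in (A.i).

Since $|F(s)-s|\le C\omega(s)$, \eqref{eq:basic} shows that $\phi^\eps$ and $\rho^\eps$ converge to $\phi^0$ in $C([0,T];L^1(\Omega))$. It also shows that $\omega(\phi^0)=0$. Hence $\phi^0=\chi_{E(t)}$ with $|E(t)|=M$. Finally,
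\[
\|\phi^\eps(t)-\phi^\eps(t')\|_{L^1}\le C\min\big\{|t-t'|^{1/2}+\eps^{1/2},\ \eps^{-1/2}|t-t'|^{1/2}\big\}\le C|t-t'|^{1/4},
\]
and interpolation completes the proof of Part (A).

\subsection{$L^2$-estimates on the forcing term}
The goal of this section is to replace $\phi^\eps$ by a nearby function that satisfies \eqref{eq:hyp} on average in time.

\begin{proposition}\label{prop:w}
There are functions $w^\eps\in H^1(0,T;L^2(\Omega))\cap L^2(0,T;H^2(\Omega))$ with $\na w^\eps\cdot n=0$ on $\pa\Omega$, equal to $\phi^\eps$ if both wells are corners, such that $w^\eps-\phi^\eps\to0$ in $C([0,T];L^2(\Omega))$ and
\begin{gather}
\sup_{t\leq T}\int_\Omega e_\eps(w^\eps)\,dx+\int_0^T\!\!\int_\Omega\eps|\pa_tw^\eps|^2+\frac1\eps q_\eps(w^\eps)^2\,dx\,dt\le C,\label{eq:w1}\\
\int_\Omega|e_\eps(w^\eps)-e_\eps(\phi^\eps)|+\eps|\na w^\eps\otimes\na w^\eps-\na\phi^\eps\otimes\na\phi^\eps|\,dx\le C\sqrt\eps\,|\Lambda^\eps(t)|,\label{eq:w2}\\
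\int_0^T\!\!\int_\Omega\eps\,(\pa_tw^\eps\na w^\eps-\pa_t\phi^\eps\na\phi^\eps)\cdot Z\,dx\,dt\to0\qquad\text{for all }Z\in C([0,T];\mathcal T).\label{eq:w3}
\end{gather}
\end{proposition}

We need two lemmas on the multiplier. The first one is essentially in \cite{MR24,JM25}.

\begin{lemma}\label{lem:Lambda}
For a.e.\ $t$ and all $Z\in\mathcal T$,
\begin{equation}\label{eq:stress}
\int_\Omega\eps\pa_t\phi^\eps\na\phi^\eps\cdot Z\,dx=\int_\Omega j_\eps(\phi^\eps)\dv Z-\eps\na\phi^\eps\otimes\na\phi^\eps:DZ\,dx-\gamma\Lambda^\eps\int_\Omega\rho^\eps\dv Z\,dx .
\end{equation}
Moreover $\int_0^T|\Lambda^\eps|^2dt\le C$, and
\begin{equation}\label{eq:je}
0\le j_\eps(\phi^\eps)-e_\eps(\phi^\eps)\le C\eps|\Lambda^\eps|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We drop the superscript $\eps$. Since $\rho=R(\phi+\ell)$, we have $g(\rho)+g^*(\phi+\ell)=\rho(\phi+\ell)$, that is,
\begin{equation}\label{eq:FY}
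\tfrac12\phi^2-g^*(\phi+\ell)=W(\rho)+\tfrac12(\rho-\phi)^2-\ell\rho .
\end{equation}
The gradient of the left-hand side is $(\phi-\rho)\na\phi$. Multiplying \eqref{eq:phi} by $\eps\na\phi$ thus gives
\[
\eps\pa_t\phi\na\phi=\dv(\eps\na\phi\otimes\na\phi)-\na\big(j_\eps(\phi)-\eps^{-1}\ell\rho\big),
\]
and \eqref{eq:stress} follows by integration by parts. By \eqref{eq:FY} we also have $j_\eps-e_\eps=\eps^{-1}\int_0^\ell\big(R(\phi+\ell)-R(\phi+s)\big)ds$, which implies \eqref{eq:je}.

Since $\Omega$ is connected and $0<|E(t)|<|\Omega|$, for each $t$ there is $Z\in C_c^1(\Omega;\R^d)$ with $\int_{E(t)}\dv Z>2$. By continuity of $t\mapsto\chi_{E(t)}$, finitely many fields suffice for $t\in[0,T]$. For small $\eps$ and each $t$, one of them satisfies $\int\rho^\eps(t)\dv Z\ge1$. Then \eqref{eq:stress} gives $|\Lambda^\eps|\le C(1+\sqrt{D^\eps})$.
\end{proof}

A smooth well spreads the forcing over a whole phase. In return, it gives control of the time derivative $\dot\ell^\eps$.

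\begin{lemma}\label{lem:ell}
If at least one well is smooth, then $|\ell^\eps|\le C\sqrt\eps$, $\ell^\eps\in H^1(0,T)$, and $\eps|\dot\ell^\eps|^2\le CD^\eps$ a.e.
\end{lemma}

\begin{proof}
Let $i$ be a smooth well. By \eqref{eq:basic}, both $\phi(t)$ and $\rho(t)$ are within $C\sqrt\eps$ of $\chi_{\{\phi(t)>1/2\}}$ in $L^2(\Omega)$. In particular $|\{\phi(t)>\frac12\}|=M+O(\sqrt\eps)$. Chebyshev's inequality gives a set $\Sigma_t$ with $|\Sigma_t|\ge c$ on which $|\phi(t)-i|+|\rho(t)-i|\le C\sqrt\eps$. On this set $\ell=g'(\rho)-\phi$. Since $g'(i)=i$, we get $|\ell|\le C\sqrt\eps$.

Take two times $t,t'$. The function $R(\phi(t)+\ell(t))-R(\phi(t)+\ell(t'))$ has a constant sign in $\Omega$. On $\Sigma_t$ its modulus is at least $c|\ell(t)-\ell(t')|$, because $R'(i)>0$. Using the mass constraint at both times, we find
\begin{align*}
c|\ell(t)-\ell(t')|&\le\Big|\int_\Omega R(\phi(t)+\ell(t))-R(\phi(t)+\ell(t'))\,dx\Big|\\
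&=\Big|\int_\Omega R(\phi(t')+\ell(t'))-R(\phi(t)+\ell(t'))\,dx\Big|\le C\|\phi(t)-\phi(t')\|_{L^2}.
\end{align*}
The result follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:w}]
Since $R'(i)<1$, the implicit function theorem gives $\ell_0>0$ and $C^2$ functions $b_0,b_1$ on $[-\ell_0,\ell_0]$ with
\[
b_i(\ell)=R(b_i(\ell)+\ell),\qquad b_i(0)=i .
\]
These are the stable constant states of the equation when $\ell$ is frozen. Let $k:=b_1-b_0$, which we may assume is at least $\frac12$, and
\[
Q(s,\ell):=\frac{R(b_0(\ell)+k(\ell)s+\ell)-b_0(\ell)}{k(\ell)}-R(s).
\]
After decreasing $\ell_0$, we have
\begin{equation}\label{eq:Q}
|Q(s,\ell)|\le C|\ell|\,\omega(s)\qquad\text{for }s\in\R,\ |\ell|\le\ell_0 .
\end{equation}
Near a well $i$, this holds because $Q$ is $C^2$ and $Q(s,0)=Q(i,\ell)=0$. Away from the wells, it follows from $|Q|\le C|\ell|(1+|s|)$, since $R$ is Lipschitz.

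If both wells are corners, then $b_i\equiv i$, and we use this to define $b_i$, $k$ and $Q$ for all $\ell\in\R$. Terms containing $\dot\ell$ below are then absent. Otherwise $|\ell^\eps|\le C\sqrt\eps\le\ell_0$ by Lemma \ref{lem:ell}. In both cases we can set
\[
w^\eps:=\frac{\phi^\eps-b_0(\ell^\eps)}{k(\ell^\eps)} .
\]
Dropping superscripts again, we have $|k-1|+\|w-\phi\|_{L^2}\le C\min\{|\ell|,\sqrt\eps\}$. Hence $\|\omega(w)\|_{L^2}\le C\sqrt\eps$ and $\int e_\eps(w)\le C$. Estimate \eqref{eq:w2} follows from $\na\phi=k\na w$ and
\[
|\Wb(w)-\Wb(\phi)|\le C|w-\phi|\big(\omega(\phi)+|w-\phi|\big).
\]
Next,
\begin{equation}\label{eq:dtw}
\pa_t\phi=k\,\pa_tw+\dot\ell\,(b_0'+k'w),
\end{equation}
so that $\int\eps|\pa_tw|^2\le CD^\eps$ by Lemma \ref{lem:ell}. Dividing \eqref{eq:phi} by $k$ gives
\[
q_\eps(w)=k^{-1}\eps\,\pa_t\phi-\eps^{-1}Q(w,\ell).
\]
We claim that $\|Q(w,\ell)\|_{L^2}\le C|\ell|\sqrt\eps$. For $|\ell|\le\ell_0$ this follows from \eqref{eq:Q}. If $|\ell|>\ell_0$, both wells are corners, so $Q(w,\ell)=\rho-\phi+\Wb'(\phi)$ and \eqref{eq:basic} applies. Therefore
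\[
\frac1\eps\int_\Omega q_\eps(w)^2\,dx\le C\big(D^\eps+|\Lambda^\eps|^2\big),
\]
and Lemma \ref{lem:Lambda} gives \eqref{eq:w1}. Finally, by \eqref{eq:dtw},
\[
\eps\pa_t\phi\na\phi-\eps\pa_tw\na w=(k^2-1)\,\eps\pa_tw\na w+\eps k\dot\ell\,\na\big(b_0'w+\tfrac12k'w^2\big).
\]
The first term is $O(\sqrt\eps)$ in $L^1((0,T)\times\Omega)$. After an integration by parts in $x$, the second contributes at most $C\eps\int_0^T|\dot\ell|\,dt\le C\sqrt\eps$ to \eqref{eq:w3}.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:Lambda} we may assume that $\Lambda^\eps\rightharpoonup\Lambda$ in $L^2(0,T)$ and that $\sqrt\eps\Lambda^\eps\to0$ a.e.

\medskip\noindent\emph{Step 1: the measures $\mu_t$.}
For $\eta\in C^1([0,T]\times\Ob)$, the Neumann condition gives
\begin{equation}\label{eq:local}
\frac d{dt}\int_\Omega\eta\,e_\eps(w^\eps)\,dx=\int_\Omega\pa_t\eta\,e_\eps(w^\eps)-\eps\pa_tw^\eps\na w^\eps\cdot\na\eta-\eta\,q_\eps(w^\eps)\pa_tw^\eps\,dx .
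\end{equation}
By \eqref{eq:w1}, the right-hand side is bounded in $L^1(0,T)$. Apply Helly's theorem to a countable set of functions $\eta\in C^1(\Ob)$ that is dense in $C(\Ob)$. We obtain a subsequence for which $\gamma^{-1}e_\eps(w^\eps(t))\,dx\to\mu_t$ on $\Ob$ for every $t$. Then (B.i) follows from \eqref{eq:w2}. Since $F(w^\eps(t))\to\chi_{E(t)}$ in $L^1(\Omega)$, lower semicontinuity gives (B.ii).

Let $\mathcal W_\eps(t):=\eps^{-1}\int_\Omega q_\eps(w^\eps(t))^2dx$. By Fatou's lemma, for a.e.\ $t$ it is bounded along a subsequence depending on $t$. Theorem \ref{thm:static} then gives (B.iii). We also claim that
\begin{equation}\label{eq:tensor}
\gamma^{-1}\eps\na w^\eps\otimes\na w^\eps\,dx\,dt\to N\otimes N\,\mu\qquad\text{on }[0,T]\times\Ob .
\end{equation}
Here $N\otimes N$ is jointly measurable in $(t,x)$, being defined by blow-up. Test both sides at time $t$ against a continuous matrix field, and call the difference $a_\eps(t)$. It is uniformly bounded. For every $L$, Theorem \ref{thm:static}(b) shows that $a_\eps\chi_{\{\mathcal W_\eps\le L\}}\to0$ a.e. Since $|\{\mathcal W_\eps>L\}|\le C/L$, we get $a_\eps\to0$ in $L^1(0,T)$, as claimed.

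\medskip\noindent\emph{Step 2: the velocity.}
By \eqref{eq:w1} and \eqref{eq:tensor}, every continuous field $Z$ satisfies
\[
\limsup_{\eps\to0}\Big|\int_0^T\!\!\int_\Omega\eps\pa_tw^\eps\na w^\eps\cdot Z\,dx\,dt\Big|\le C\|N\cdot Z\|_{L^2(\mu)} .
\]
So, along a subsequence, $-\gamma^{-1}\eps\pa_tw^\eps\na w^\eps\,dx\,dt\to v\mu$, where $v\in L^2(\mu)$ is parallel to $N$. Integrating \eqref{eq:local} in time and using \eqref{eq:w1} gives \eqref{eq:flow}.

Let $\mathsf s$ be the signed distance to $\pa\Omega$, negative in $\Omega$. Take $\varphi\in C_c^\infty(\R)$ with $\varphi(0)=0$ and $\varphi'(0)=1$. As $\delta\to0$, the functions $\mathsf s_\delta:=\delta\varphi(\mathsf s/\delta)$ satisfy
\begin{equation}\label{eq:sdelta}
\mathsf s_\delta=0\text{ on }\pa\Omega,\qquad\mathsf s_\delta\to0\text{ uniformly},\qquad\na\mathsf s_\delta\to n\,\chi_{\pa\Omega}\text{ pointwise and boundedly}.
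\end{equation}
Using $\mathsf s_\delta\eta$ in \eqref{eq:flow}, we find $v\cdot n=0$ $\mu$-a.e.\ on $(0,T)\times\pa\Omega$. There $N=\pm n$, so $v=0$.

\medskip\noindent\emph{Step 3: the motion law and the angle condition.}
Divide \eqref{eq:stress} by $\gamma$, take $Z\in C([0,T];\mathcal T)$, and integrate in time. We pass to the limit using \eqref{eq:w2}, \eqref{eq:w3}, \eqref{eq:je}, \eqref{eq:tensor} and Part (A):
\[
-\int v\cdot Z\,d\mu=\int\dv_{T_x\mu_t}Z\,d\mu-\int_0^T\Lambda(t)\int_{E(t)}\dv Z\,dx\,dt .
\]
Since $Z\cdot n=0$, we have $\int_{E(t)}\dv Z\,dx=-\int_{\pa^*E(t)}\Theta^{-1}\nu\cdot Z\,d\mu_t$. The space $\mathcal T$ is separable. Hence, for a.e.\ $t$, the measure $\mu_t$ satisfies \eqref{eq:mc} for all $Z\in\mathcal T$, with
\[
h:=v+\frac\Lambda\Theta\,\nu\,\chi_{\pa^*E(t)}\in L^2(\mu).
\]
This shows that $(\mu_t)$ is an $L^2$-flow up to the boundary, and it proves (C.i).

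\medskip\noindent\emph{Step 4: $v$ transports $E(t)$.}
For $\eta\in C^1_c((0,T)\times\Omega)$ we have $|\iint\eta\,\pa_tF(\phi^\eps)|^2\le C\iint\eta^2d\mu_t^\eps dt$. Together with (B.ii), this shows that the space-time derivative $D\phi^0$ satisfies $|D\phi^0|=\vartheta\mu$ in $(0,T)\times\Omega$ for some density $\vartheta$. By \eqref{eq:flow}, $\pi:=\pa_t\mu+\dv(v\mu)$ is a finite measure in the same set.

At $|D\phi^0|$-a.e.\ point $z_0=(t_0,x_0)$ the following holds. The point lies in the reduced boundary of $\{\phi^0=1\}\subset\R^{d+1}$, with tangent hyperplane $H$. It is a $\mu$-Lebesgue point of $\vartheta$ and $v$, with $\vartheta(z_0)>0$. Finally, $|\pi|(B_r(z_0))=O(\mu(B_r(z_0)))$ as $r\to0$. At such a point, the measures $r^{-d}\mu(z_0+r\,\cdot)$ converge to $\vartheta(z_0)^{-1}\mathcal H^d\lfloor H$. Testing $\pi$ with $r^{1-d}\eta((z-z_0)/r)$ and letting $r\to0$ gives
\[
\int_H(1,v(z_0))\cdot\na_{t,x}\eta\,d\mathcal H^d=0\qquad\text{for all }\eta\in C_c^1(\R^{d+1}).
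\]
Thus $(1,v(z_0))\in H$. In other words, $\pa_t\phi^0+v\cdot\na\phi^0=0$ as measures. This is (C.ii) for $\eta$ compactly supported in $(0,T)\times\Omega$. The identity contains no space derivative of $\eta$, so a cutoff in $x$ extends it to all admissible $\eta$.

\medskip\noindent\emph{Step 5: dissipation.}
Let $Z\in C_c^1((s,t)\times\Omega;\R^d)$. By \eqref{eq:w3}, the Cauchy-Schwarz inequality, \eqref{eq:w2} and \eqref{eq:tensor},
\[
\Big|\int v\cdot Z\,d\mu\Big|\le\liminf_{\eps\to0}\Big(\frac1\gamma\int_s^tD^\eps\Big)^{1/2}\|Z\|_{L^2(\mu)} .
\]
Since $v=0$ on $\pa\Omega$, we get $\int_s^t\int_{\Ob}|v|^2d\mu\le\gamma^{-1}\liminf\int_s^tD^\eps$. By \eqref{eq:je} and (B.i), $\mathscr J_\eps(\phi^\eps(t))\to\gamma\mu_t(\Ob)$ for a.e.\ $t$. So (C.iii) follows from \eqref{eq:diss}.\qed

\section{Proof of Theorem \ref{thm:static}}\label{sec:static}
In case (N) we set $\zeta\equiv1$. In case (I), $\zeta\in C_c^\infty(\Omega;[0,1])$ is an arbitrary cutoff, on which constants may depend. We write $u$, $e_\eps$, $\xi_\eps$, $q_\eps$ for $u^\eps$, $e_\eps(u^\eps)$, and so on. We fix the exponent $p:=2+\frac2d$, for which $H^1\subset L^p$. By \eqref{eq:W} and \eqref{eq:hyp},
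\begin{equation}\label{eq:norms}
\|q_\eps\|_{L^2}+\|\omega(u)\|_{L^2}\le C\eps^{1/2},\qquad\|u\|_{H^1}+\|\eps\Delta u\|_{L^2}\le C\eps^{-1/2}.
\end{equation}
The tensor $e_\eps\Id-\eps\na u\otimes\na u$ belongs to $W^{1,1}(\Omega)$ and has divergence $-q_\eps\na u$. So for $Z\in\mathcal T$ with compact support in $\Omega^*$,
\begin{equation}\label{eq:fv}
\int_\Omega(e_\eps\Id-\eps\na u\otimes\na u):DZ\,dx=\int_\Omega q_\eps\na u\cdot Z\,dx .
\end{equation}

\subsection{$L^1$-estimate on the discrepancy}\label{subsec:disc}
Proposition \ref{prop:disc} comes from the following integral form of Modica's inequality. The point is that its constant does not depend on the potential.

\begin{lemma}\label{lem:Modica}
Let $\Psi\in C^1(\R)$ satisfy $\Psi\ge1$, with $\Psi'$ of at most linear growth. Let $u\in H^2(\Omega)$, with $\na u\cdot n=0$ in case (N). Set
\[
P:=\tfrac12|\na u|^2-\Psi(u),\qquad q:=\Delta u-\Psi'(u).
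\]
Then for every nonnegative $\varphi\in C_c(\R)$,
\[
\int_\Omega\zeta^2\varphi(u)P_+\,dx\le C\left(\int_\R\frac{\varphi}{\sqrt\Psi}\,ds\right)\int_\Omega q^2+|\na u|^2\,dx,
\]
where $C$ depends only on $\Omega$ and $\zeta$.
\end{lemma}

\begin{proof}
Both sides are continuous with respect to $u\in H^2(\Omega)$, so we may assume $u\in C^\infty(\Ob)$. In case (N) we approximate by finite sums of Neumann eigenfunctions, which preserves the boundary condition.

\medskip\noindent\emph{Step 1: a pointwise inequality.}
The set $\{\na u\ne0\}$ is a neighborhood of $\{P\ge0\}$ in $\Ob$. On it we define
\[
a:=\frac{\na u}{|\na u|},\qquad Y:=(a\cdot\na)a-(\dv a)\,a=\frac{D^2u\,\na u-\Delta u\,\na u}{|\na u|^2}.
\]
Since $\na P=D^2u\na u-\Psi'(u)\na u$ and $Y\cdot a=-\dv a$, we have
\begin{equation}\label{eq:gradP}
\na P=|\na u|^2\,Y+q\na u,\qquad|\dv a|\le|Y| .
\end{equation}
With $\Pi:=\Id-a\otimes a$ we have $Da=\Pi D^2u/|\na u|$. Hence $\tr((Da)^2)=|\Pi D^2u\,\Pi|^2/|\na u|^2\ge0$, and
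\[
\dv Y=\tr\big((Da)^2\big)-(\dv a)^2\ge-|Y|^2 .
\]
Let $y:=|\na u||Y|$ on $\{P>0\}$ and $y:=0$ elsewhere. The fields $P_+Y$ and $P_+a$, extended by zero, are Lipschitz on $\Ob$. Using \eqref{eq:gradP} and $P_+\le\frac12|\na u|^2$, we find almost everywhere
\begin{equation}\label{eq:key}
\dv(P_+Y)\ge y^2-|q|y-P_+|Y|^2\ge\tfrac12y^2-|q|y ,
\end{equation}
as well as
\begin{equation}\label{eq:aux}
|\na P_+|\le|\na u|(y+|q|),\qquad P_+|\dv a|\le P_+|Y|\le\tfrac12|\na u|\,y .
\end{equation}

\noindent\emph{Step 2: an $L^2$ bound on $y$.}
Multiply \eqref{eq:key} by $\zeta^2$ and integrate. In case (I), \eqref{eq:aux} gives $\int\zeta^2\dv(P_+Y)\le C\int\zeta|\na u|y$. In case (N), we differentiate $\na u\cdot n=0$ along the tangent vector $\na u$. This gives $Y\cdot n=-a\cdot Dn\,a$ on $\pa\Omega$, which is bounded by the curvature of $\pa\Omega$. By the trace inequality in $W^{1,1}$ and \eqref{eq:aux},
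\[
\int_\Omega\dv(P_+Y)\,dx\le C\int_{\pa\Omega}P_+\,d\Hd\le C\int_\Omega|\na u|^2+|\na u|(y+|q|)\,dx .
\]
In both cases Young's inequality yields
\begin{equation}\label{eq:y}
\int_\Omega\zeta^2y^2\,dx\le C\int_\Omega q^2+|\na u|^2\,dx .
\end{equation}

\noindent\emph{Step 3: conclusion.}
Let $\beta(s):=\int_{-\infty}^s\varphi/\sqrt{2\Psi}$. On $\{P>0\}$ we have $|\na u|>\sqrt{2\Psi(u)}$, so $\beta'(u)|\na u|\ge\varphi(u)$. The field $\zeta^2\beta(u)P_+a$ has no flux through $\pa\Omega$. Therefore
\[
\int_\Omega\zeta^2\varphi(u)P_+\le\int_\Omega\zeta^2P_+\,a\cdot\na\beta(u)=-\int_\Omega\beta(u)\dv(\zeta^2P_+a)\le C\|\beta\|_{L^\infty}\int_\Omega|\na u|\big(\zeta y+|q|+|\na u|\big),
\]
by \eqref{eq:aux}. We conclude with \eqref{eq:y}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:disc}]
Choose $\zeta=1$ on $\mathcal K$ and apply Lemma \ref{lem:Modica} with $\Psi=1+\eps^{-2}\Wb$. Then $\xi_\eps=\eps(P+1)$ and $q=q_\eps/\eps$, so that $\eps\int q^2+|\na u|^2\le C$. Let $K:=\eps^{-3d}$, and take $\chi_{[-K,K]}\le\varphi\le\chi_{[-2K,2K]}$. We have
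\[
\int_\R\frac\varphi{\sqrt\Psi}\,ds\le\int_{-2K}^{2K}\frac{\eps\,ds}{\sqrt{\eps^2+c\,\omega(s)^2}}\le C\eps|\log\eps| .
\]
Hence $\int_{\{|u|\le K\}}\zeta^2(\xi_\eps)_+\le C\eps|\log\eps|$. For the remaining set, let $z:=\mathrm{sign}(u)(|u|-K)_+$. By \eqref{eq:norms}, $\|z\|_{L^2}^2\le K^{2-p}\|u\|_{L^p}^p\le C\eps^4$, and so
\[
\int_{\{|u|>K\}}\zeta^2\eps|\na u|^2\,dx=-\int_\Omega\eps z\,\dv(\zeta^2\na u)\,dx\le C\eps^{3/2}.\qedhere
\]
\end{proof}

\subsection{Lower density bound}
We first record that $u$ varies at scale $\eps$, and that little energy sits near the wells.

\begin{lemma}\label{lem:tail}
For all $\delta>0$ we have $\int_{\{\omega(u)<\delta\}}\zeta^2e_\eps\,dx\le C\delta$. Moreover,
\begin{equation}\label{eq:H2}
\int_\Omega\zeta^2\big(\eps^3|D^2u|^2+\omega(u)^{-1/2}e_\eps\big)\,dx\le C ,
\end{equation}
where the last term is defined as $0$ on $\{\omega(u)=0\}$.
\end{lemma}

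\begin{proof}
We may assume $\delta\le s_0$. Let $T_\delta(s):=\max\{-\delta,\min\{s,\delta\}\}$. Let $\beta$ be the continuous function equal to $T_\delta(s)$ for $s\le\frac14$, equal to $T_\delta(s-1)$ for $s\ge\frac34$, and affine in between. By \eqref{eq:W}, on $\{\omega<\delta\}$ we have $\beta'=1$ and $\beta\Wb'\ge c\Wb$. Elsewhere $\beta'\ge-4\delta$ and $\beta\Wb'\ge-C\delta\Wb$. The first claim then follows from
\[
\int_\Omega\zeta^2\Big(\eps\beta'(u)|\na u|^2+\frac1\eps\beta(u)\Wb'(u)\Big)dx=-\int_\Omega\beta(u)\big(\zeta^2q_\eps+\eps\na\zeta^2\cdot\na u\big)dx\le C\delta .
\]
Summing over dyadic $\delta$ bounds the second term in \eqref{eq:H2}. The first term is bounded by \eqref{eq:norms} and the $H^2$ estimate for the Laplacian (interior, or with Neumann condition).
\end{proof}

The next lemma is where a rate in Proposition \ref{prop:disc} is needed. We do not try to control the density ratios at every point. We only do so outside a set of small energy.

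\begin{lemma}\label{lem:density}
For $\mu$-a.e.\ $x\in\Omega$, we have $\liminf_{r\to0}r^{1-d}\mu(B_r(x))>0$.
\end{lemma}

\begin{proof}
Fix an open set $\Omega'\Subset\Omega$ and $r_0\in(0,1)$ with $\Omega'':=\Omega'+B_{3r_0}\Subset\Omega$. Take $\zeta=1$ on $\Omega''$ and $\eps<r_0$. Let $m_\eps:=e_\eps\,dx$.

\medskip\noindent\emph{Step 1: the scale $\eps$.}
For $\delta\in(0,1)$, let $\mathcal B_1:=\{x\in\Omega'\,;\,m_\eps(B_\eps(x))<\delta^3\eps^{d-1}\}$. We claim that
\begin{equation}\label{eq:B1}
m_\eps(\mathcal B_1)\le C\delta^{1/(d+1)} .
\end{equation}
Tile $\R^d$ by cubes of diameter $\eps/2$. If a cube $\mathcal Q$ meets $\mathcal B_1$, then $m_\eps(\mathcal Q)\le\delta^3\eps^{d-1}$. So the set $\mathcal Q_\delta:=\mathcal Q\cap\{\omega(u)\ge\delta\}$ has measure at most $C\delta|\mathcal Q|$. The function $z:=\eps^{1/2}|\na u|+\eps^{-1/2}\omega(u)$ satisfies $c\,e_\eps\le z^2\le Ce_\eps$. By the H\"older inequality and the Sobolev inequality on $\mathcal Q$,
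\[
\int_{\mathcal Q_\delta}z^2\le C\Big(\frac{|\mathcal Q_\delta|}{|\mathcal Q|}\Big)^{1-\frac2p}\int_{\mathcal Q}z^2+\eps^2|\na z|^2\le C\delta^{\frac1{d+1}}\int_{\mathcal Q}e_\eps+\eps^3|D^2u|^2 .
\]
Summing over these cubes and using both parts of Lemma \ref{lem:tail} gives \eqref{eq:B1}.

\medskip\noindent\emph{Step 2: the scales between $\eps$ and $r_0$.}
Let $\sigma_\eps:=\big(\eps^{-1/2}(\xi_\eps)_++|q_\eps||\na u|\big)dx$. By Proposition \ref{prop:disc} and \eqref{eq:norms}, $\sigma_\eps(\Omega'')\le C$. For $L>0$, let $\mathcal B_2$ be the set of $x\in\Omega'$ such that $\sigma_\eps(B_r(x))>L\,m_\eps(B_r(x))$ for some $r\le r_0$. Besicovitch's covering theorem gives $m_\eps(\mathcal B_2)\le C/L$.

Let $x\in\mathcal G_\eps:=\Omega'\setminus(\mathcal B_1\cup\mathcal B_2)$ and $m(r):=m_\eps(B_r(x))$. The tensor in \eqref{eq:fv} has trace $(d-1)e_\eps-\xi_\eps$ and is bounded above by $e_\eps\Id$. Testing \eqref{eq:fv} with radial approximations of $(y-x)\chi_{B_r(x)}(y)$, we get for a.e.\ $r\le r_0$
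\[
rm'(r)\ge(d-1)m(r)-\int_{B_r(x)}(\xi_\eps)_++r|q_\eps||\na u|\,dy\ge\big(d-1-L\sqrt\eps-Lr\big)m(r).
\]
Thus $\frac d{dr}\log(r^{1-d}m)\ge-L(1+\sqrt\eps/r)$. We integrate from $\eps$ and use $\sqrt\eps|\log\eps|\le1$:
\begin{equation}\label{eq:lower}
m_\eps(B_r(x))\ge\delta^3e^{-2L}r^{d-1}\qquad\text{for }x\in\mathcal G_\eps,\ \eps\le r\le r_0 .
\end{equation}

\noindent\emph{Step 3: the limit.}
Let $\mathcal G$ be the closed set of cluster points of sequences $x_\eps\in\mathcal G_\eps$. By \eqref{eq:lower}, $\gamma\mu(\overline B_{2r}(x))\ge\delta^3e^{-2L}r^{d-1}$ for all $x\in\mathcal G$ and $r\le r_0$. An open set compactly contained in $\Omega'\setminus\mathcal G$ is disjoint from $\mathcal G_\eps$ for small $\eps$. Hence $\mu(\Omega'\setminus\mathcal G)\le C(\delta^{1/(d+1)}+L^{-1})$. Since $\delta$, $L$ and $\Omega'$ are arbitrary, the lemma follows.
\end{proof}

\subsection{Equipartition of the energy and rectifiability}
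We now prove that $\mu$ is rectifiable, together with (b) and (c). The limits in (b) are determined by $\mu$, so it suffices to argue along subsequences. For (c) we start from one that realizes the lower limit.

We may assume that $\gamma^{-1}\eps\na u\otimes\na u\,dx\to S\mu$, where $S(x)$ is a nonnegative symmetric matrix. Since $\eps|\na u|^2=e_\eps+\xi_\eps$, we have $\gamma^{-1}\xi_\eps\,dx\to(\tr S-1)\mu$. Proposition \ref{prop:disc} gives $\tr S\le1$. By the Cauchy-Schwarz inequality, we may then assume that $-\gamma^{-1}q_\eps\na u\,dx\to h\mu$, where $h$ satisfies the bound in (c). The limit of \eqref{eq:fv} is
\begin{equation}\label{eq:fvlim}
\int(\Id-S):DZ\,d\mu=-\int h\cdot Z\,d\mu .
\end{equation}

\noindent\emph{Step 1: a monotonicity formula.}
For $x\in\Omega$ let $Z_x(y):=y-x$. In case (N), for $x\in\pa\Omega$ let
\[
Z_x(y):=y-x-\big((y-x)\cdot\na\mathsf s(y)-\mathsf s(y)\big)\na\mathsf s(y),
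\]
where $\mathsf s$ is again the signed distance. This field is tangent to $\pa\Omega$. In both cases $Z_x(x)=0$ and $|DZ_x(y)-\Id|\le C|y-x|$ near $x$. Take a smooth nonincreasing $\varphi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set $\varphi_r(y):=\varphi(|y-x|/r)$ and
\[
I(r):=\int\varphi_r\,d\mu,\qquad J(r):=\int\varphi_r\,(1-\tr S)\,d\mu\ge0 .
\]
Let $x\in\mathrm{supp}\,\mu$ be a $\mu$-Lebesgue point of $h$ and $S$. The function $\varphi_r$ is a superposition of characteristic functions of balls centered at $x$. So $\int\varphi_r|h|\,d\mu\le C_xI(r)$ for small $r$, and $J(r)/I(r)\to1-\tr S(x)$ as $r\to0$. We insert $\varphi_rZ_x$ in \eqref{eq:fvlim} and use $0\le\Id-S\le\Id$:
\[
(d-1-Cr)I(r)+J(r)-(1+Cr)\,rI'(r)\le C_x\,r\,I(r).
\]
Hence, for small $r$,
\begin{equation}\label{eq:mono}
\frac d{dr}\log\big(r^{1-d}I(r)\big)\ge-C_x+\frac{J(r)}{2r\,I(r)} .
\end{equation}
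In particular $\limsup_{r\to0}r^{1-d}\mu(B_r(x))<\infty$ for $\mu$-a.e.\ $x\in\Omega^*$, so that $\mu\ll\Hd$.

\medskip\noindent\emph{Step 2: the interior.}
If $\tr S(x)<1$, then \eqref{eq:mono} forces $r^{1-d}I(r)\to0$ as $r\to0$. By Lemma \ref{lem:density}, we conclude that $\tr S=1$ $\mu$-a.e.\ in $\Omega$.

Consider the varifolds with weight $\gamma^{-1}\eps|\na u|^2dx$ and tangent plane $(\na u)^\perp$. A subsequence converges in $\Omega$ to a varifold with weight $(\tr S)\mu=\mu$, whose first variation is the left-hand side of \eqref{eq:fvlim}. Allard's rectifiability theorem \cite[Theorem 42.4]{S83} states that a varifold with locally bounded first variation, and with positive density almost everywhere for its weight, is rectifiable. So $\mu$ is rectifiable in $\Omega$, and $S=N\otimes N$ there.

\medskip\noindent\emph{Step 3: the boundary, in case (N).}
Since $\mu\ll\Hd$, the measure $\mu\lfloor\pa\Omega$ is rectifiable, with $N=\pm n$. Insert $Z=\mathsf s_\delta\na\mathsf s$ in \eqref{eq:fvlim}. By \eqref{eq:sdelta}, the limit $\delta\to0$ gives $\int_{\pa\Omega}(1-n\cdot Sn)\,d\mu=0$. Since $S\ge0$ and $\tr S\le1$, this forces $S=n\otimes n$ $\mu$-a.e.\ on $\pa\Omega$.

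\medskip
We have shown that $S=N\otimes N$ on $\Omega^*$, so \eqref{eq:fvlim} is \eqref{eq:mc}. Moreover $\xi_\eps\,dx\to0$ weakly. Since $|\xi_\eps|=2(\xi_\eps)_+-\xi_\eps$, the convergence holds in $L^1_{loc}(\Omega^*)$. This proves (b) and (c).

\subsection{Integrality}
It remains to prove (a). We use the following version of Allard's strong constancy lemma \cite{A86}; its short proof follows \cite{DDG18}. Here $B'_r$ denotes a ball in $\R^{d-1}$.

\begin{lemma}\label{lem:const}
Let $m_k$, $X_k$, $Y_k$ be bounded in $L^1(B'_1)$, with $\na m_k=\dv X_k+Y_k$. Assume that $X_k\to0$ in $L^1(B_1')$ and that $m_k$ converges to a constant $m$ in distributions. Then $m_k\to m$ in measure on $B'_{1/2}$.
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(B'_1)$ equal to $1$ on $B'_{1/2}$. Then $\na(\eta m_k)=\dv(\eta X_k)+\tilde Y_k$, with $\tilde Y_k$ bounded in $L^1$ and supported in $\mathrm{supp}\,\eta$. After mollifying at a small enough scale depending on $k$, we may assume that these functions are smooth. If $\Gamma$ is the fundamental solution of the Laplacian, then
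\[
\eta m_k=\sum_{i,j}\pa_i\pa_j\Gamma*(\eta X_k^{ij})+\sum_i\pa_i\Gamma*\tilde Y_k^i .
\]
The first sum tends to $0$ in distributions. It also tends to $0$ in measure, by the Calder\'on-Zygmund weak $L^1$ estimate. The second sum is precompact in $L^1_{loc}$, because $\na\Gamma\in L^1_{loc}$. It therefore converges in $L^1_{loc}$ to its distributional limit $\eta m$.
\end{proof}

\noindent\emph{Step 1: blow-up.}
By \eqref{eq:norms} and \eqref{eq:H2}, we may assume that
\[
\big(|q_\eps||\na u|+\eps^3|D^2u|^2+\omega(u)^{-1/2}e_\eps\big)dx\to\sigma
\]
for a Radon measure $\sigma$ on $\Omega^*$. At $\mu$-a.e.\ $x_0$ the following holds. The measure $\mu$ has an approximate tangent plane with multiplicity $\theta\in(0,\infty)$, equal to $T_{x_0}\pa\Omega$ if $x_0\in\pa\Omega$. The point is a Lebesgue point of $N\otimes N$. Finally, $\sigma(\overline B_r(x_0))=O(r^{d-1})$. We fix such a point and show that $\theta\in\mathbb N$.

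Choose coordinates $x=(x',x_d)$ in which $x_0=0$ and the tangent plane is $\{x_d=0\}$. If $x_0\in\pa\Omega$, let the last basis vector $\mathbf e_d$ be the inner normal. Take $r_k\to0$. The part of $r_k^{-1}\Omega$ in the cylinder $B_1'\times(-1,1)$ is
\[
\mathcal C_k=\{x'\in B'_1,\ \psi_k(x')<x_d<1\},
\]
where $\psi_k\equiv-1$ if $x_0\in\Omega$, and $\psi_k\to0$ in $C^2$ if $x_0\in\pa\Omega$.

Set $u_k(x):=u^\eps(r_kx)$ and $\eps_k:=\eps/r_k$, and let $e_k,\xi_k,q_k$ be the quantities associated with $u_k$ and $\eps_k$. By (b) and the choice of $x_0$, we can take $\eps=\eps(k)$ so small that $\eps_k\to0$ and
\begin{gather}
e_k\,dx\to\gamma\theta\,\Hd\lfloor\{x_d=0\}\quad\text{in }B_2,\label{eq:bu1}\\
\int_{\mathcal C_k}|\xi_k|+\eps_k|\na'u_k|^2+|q_k||\na u_k|\,dx\to0,\label{eq:bu2}\\
\int_{\mathcal C_k}\eps_k^3|D^2u_k|^2+\omega(u_k)^{-1/2}e_k\,dx\le C .\label{eq:bu3}
\end{gather}
Here $\na'$ is the gradient in $x'$. We used that the integral of $|q_\eps||\na u|$ rescales with the factor $r_k^{2-d}$, and all the others with the factor $r_k^{1-d}$.

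\medskip\noindent\emph{Step 2: the energy on vertical lines.}
Take $\varphi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$, and let
\[
m_k(x'):=\int_{\psi_k(x')}^1\varphi(x_d)\,e_k(x',x_d)\,dx_d .
\]
By \eqref{eq:bu1}, $m_k\to\gamma\theta$ in distributions. For $i<d$ and $\eta\in C_c^1(B'_1)$, the field $\eta(x')\varphi(x_d)(\mathbf e_i+\pa_i\psi_k(x')\mathbf e_d)$ is tangent to the boundary of $r_k^{-1}\Omega$. Inserting it in \eqref{eq:fv} gives $\na'm_k=\dv X_k+Y_k$, with
\[
\|X_k\|_{L^1}+\|Y_k\|_{L^1}\le C\int_{\mathcal C_k}\eps_k|\na'u_k||\na u_k|+\|\na'\psi_k\|_{C^1}\,e_k+|q_k||\na u_k|\,dx\to0 .
\]
By Lemma \ref{lem:const}, $m_k\to\gamma\theta$ in measure on $B'_{1/2}$.

By Fubini's theorem and Chebyshev's inequality, we can now choose $x_k'\in B'_{1/2}$ with $m_k(x'_k)\to\gamma\theta$ such that the vertical segment of $\mathcal C_k$ over $x'_k$ has the following properties:
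\begin{itemize}
\item the one-dimensional versions of \eqref{eq:bu2} and \eqref{eq:bu3} hold on it;
\item the integral of $e_k$ over its part in $\{|x_d|\ge\frac14\}$ tends to $0$;
\item $u_k$ and $\na u_k$ restrict to $H^1$ functions on it, and, if $x_0\in\pa\Omega$, the Neumann condition holds at its lower endpoint.
\end{itemize}
Let $U_k(s):=u_k(x'_k,\eps_ks)$ on $I_k:=\eps_k^{-1}\big[\max\{\psi_k(x'_k),-\frac12\},\frac12\big]$, and $P_k:=\frac12|U_k'|^2-\Wb(U_k)$. Then $|I_k|\to\infty$ and
\begin{equation}\label{eq:1d}
\int_{I_k}\tfrac12|U_k'|^2+\Wb(U_k)\to\gamma\theta,\qquad\int_{I_k}|P_k|\to0,\qquad\int_{I_k}|U_k''|^2\le C .
\end{equation}
Moreover, the energy of $U_k$ on $\{\omega(U_k)\le\delta\}$ is at most $C\sqrt\delta$ for every $\delta>0$.

\medskip\noindent\emph{Step 3: counting the transitions.}
By \eqref{eq:1d}, $U'_k$ is bounded in $H^1(I_k)$, hence uniformly. So $P_k'=U_k'(U_k''-\Wb'(U_k))$ is bounded in $L^2(I_k)$. Since $P_k\to0$ in $L^1$, it follows that $P_k\to0$ uniformly.

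We claim that $\omega(U_k)\to0$ at both endpoints of $I_k$. On $\{|\eps_ks|\ge\frac14\}$ the function $\omega(U_k)$ tends to $0$ in $H^1$, hence uniformly. This leaves the lower endpoint when $x_0\in\pa\Omega$. There the Neumann condition reads $U'_k=\na'\psi_k\cdot\eps_k\na'u_k$. The function $s\mapsto\eps_k\na'u_k(x'_k,\eps_ks)$ is bounded in $H^1(I_k)$, so $U'_k\to0$ at this endpoint. Since $P_k\to0$, the claim follows.

Fix $\delta\in(0,\frac14)$. For large $k$, the endpoints of $I_k$ lie in $\{\omega(U_k)<\delta\}$, and on $\{\omega(U_k)\ge\delta\}$ we have $\frac12|U_k'|^2\ge c\delta^2-|P_k|>0$. So $U_k$ is strictly monotone on each component of $\{\omega(U_k)>\delta\}$, and $\omega(U_k)=\delta$ at both ends of the component. The image of each component must then be $(\delta,1-\delta)$. Let $n_k$ be the number of components. We have
\[
0\le\tfrac12|U_k'|^2+\Wb(U_k)-\sqrt{2\Wb(U_k)}\,|U'_k|\le|P_k| ,
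\]
and therefore
\[
\limsup_{k\to\infty}\Big|\gamma\theta-n_k\int_\delta^{1-\delta}\sqrt{2\Wb}\,\Big|\le C\sqrt\delta .
\]
Letting $\delta\to0$ gives $\theta\in\mathbb N$. It also gives $n_k=\theta$ for small $\delta$ and large $k$.

\medskip\noindent\emph{Step 4: parity.}
Assume that $u^\eps\to\chi_E$. Then $\|\na\chi_E\|\le\mu$, because $|\na F(u)|\le\gamma^{-1}e_\eps$. At $\mu$-a.e.\ $x_0\in\Omega$, the blow-up $E_0$ of $E$ is a half-space bounded by $\{x_d=0\}$ if $x_0\in\pa^*E$, and is $\emptyset$ or $\R^d$ otherwise. In Steps 1 and 2 we can also require that $u_k\to\chi_{E_0}$ in $L^1$, on the cylinder and on the chosen segment. The two end values of $U_k$ are then close to different wells exactly when $x_0\in\pa^*E$. This happens exactly when $n_k$ is odd, which completes the proof of Theorem \ref{thm:static}.\qed

\appendix

\section{Proof of Propositions \ref{prop:AC} and \ref{prop:wp}}\label{app:AC}
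\begin{proof}[Proof of Proposition \ref{prop:AC}]
(i) By (H1), $g^*$ is convex and differentiable, and $R$ is $\frac1{2A}$-Lipschitz. We have $R(s)=\rho$ if and only if $s\in\pa g(\rho)$. Now
\[
g(\rho)-g(i)-s(\rho-i)=W(\rho)+\tfrac12(\rho-i)^2-(s-i)(\rho-i).
\]
Taking $s=i$ shows that $R(i)=i$. If $i$ is a corner and $|s-i|\le c$, the right-hand side is nonnegative for $\rho$ near $i$, hence for all $\rho$ by convexity. So $R(s)=i$. If $i$ is smooth, (H2) gives $g''(i)>1$, and $R=(g')^{-1}$ near $i$.

(ii) The formula for $\Wb$ as a minimum and (H2) give $c\,\omega^2\le\Wb\le\frac12\omega^2$. The other properties follow from $\Wb'(s)=s-R(s)$ and (i).

(iii) The function $\ell\mapsto\int R(\phi+\ell)$ is continuous and nondecreasing. Its limit is at most $0$ at $-\infty$ and at least $|\Omega|$ at $+\infty$, so it takes the value $M$. For such an $\ell$, $R(\phi+\ell)$ is the unique pointwise minimizer of $g(\rho)-\rho(\phi+\ell)$, hence the unique solution of \eqref{eq:rhophi}. Given $\phi_1,\phi_2$, the corresponding densities $\rho_1,\rho_2$ have the same mass, so (H1) gives
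\[
2A\|\rho_1-\rho_2\|_{L^2}^2\le\int_\Omega(\rho_1-\rho_2)(\phi_1+\ell_1-\phi_2-\ell_2)=\int_\Omega(\rho_1-\rho_2)(\phi_1-\phi_2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wp}]
Problem \eqref{eq:phi} is a globally Lipschitz perturbation of the Neumann heat equation in $L^2(\Omega)$. Existence, uniqueness and regularity follow from the contraction principle and maximal $L^2$ regularity. Let $\Phi(\phi):=\max\{\int\rho\phi-g(\rho)\,;\,\int\rho=M\}$. This convex functional has the continuous subgradient $\rho_\phi$, so it is $C^1$ on $L^2(\Omega)$ with gradient $\rho_\phi$. Since $\mathscr J_\eps(\phi)=\int(\frac\eps2|\na\phi|^2+\frac1{2\eps}\phi^2)-\frac1\eps\Phi(\phi)$, the chain rule gives \eqref{eq:diss}.
\end{proof}

\section{The modified De Giorgi conjecture}\label{app:DG}
De Giorgi's conjecture, in the modified form of \cite{RS06}, asserts that the functional in \eqref{eq:hyp} with the quartic potential $\Gamma$-converges, at sets with $C^2$ boundary, to a multiple of the perimeter plus the Willmore energy. The upper bound is due to Bellettini and Paolini \cite{BP93}. The lower bound was proved in \cite{RS06} for $d=2,3$. Theorem \ref{thm:static} gives it in every dimension.

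\begin{corollary}
Let $d\ge2$ and $W_4(s):=\frac12s^2(1-s)^2$. Case (I) of Theorem \ref{thm:static} holds with $W_4$ in place of $\Wb$. In particular, if $E\subset\Omega$ has $C^2$ boundary in $\Omega$ and $u^\eps\in H^2(\Omega)$ converges to $\chi_E$ in $L^1(\Omega)$, then
\[
\liminf_{\eps\to0}\int_\Omega\frac\eps2|\na u^\eps|^2+\frac{W_4(u^\eps)}\eps+\frac1\eps\Big(\eps\Delta u^\eps-\frac{W_4'(u^\eps)}\eps\Big)^2dx\ge\frac16\int_{\pa E\cap\Omega}(1+\kappa^2)\,d\Hd .
\]
\end{corollary}

\begin{proof}
Assume \eqref{eq:hyp} for $W_4$, and let $q_\eps$ be defined with $W_4$. The potential $\Wb$ equal to $W_4$ on $[0,1]$ and to $\frac12\omega^2$ elsewhere satisfies \eqref{eq:W}, with $\gamma=\frac16$. The function $b:=W_4'\chi_{\R\setminus[0,1]}$ is nondecreasing, and
\[
|W_4'-\Wb'|\le|b|,\qquad0\le W_4-\Wb\le b^2 .
\]
Let $b_L$ be the truncation of $b$ at the levels $\pm L$, and let $\zeta\in C_c^\infty(\Omega;[0,1])$. Multiplying $q_\eps$ by $\zeta^2b_L(u^\eps)$ and integrating by parts, we get
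\[
\|\zeta b_L(u^\eps)\|_{L^2}\le\eps\big(\|q_\eps\|_{L^2}+C\eps\|\na u^\eps\|_{L^2}\big)\le C\eps^{3/2}.
\]
Letting $L\to\infty$ gives $\int\zeta^2b(u^\eps)^2\le C\eps^3$. So on every smooth $\Omega'\Subset\Omega$, \eqref{eq:hyp} holds for $\Wb$, and the two energy densities differ by $o(1)$ in $L^1(\Omega')$. This gives (a) and (b). Then (c) follows from \eqref{eq:fv}, written for $W_4$, and the Cauchy-Schwarz inequality.

For the last statement, pass to a subsequence that realizes the lower limit, which we may assume finite, and along which the energy measures converge to some $\mu$. We have $\mu\ge\Hd\lfloor(\pa E\cap\Omega)$. By the locality theorem \cite{S09,Me13}, the $L^2$ generalized mean curvature of an integral varifold agrees almost everywhere, on any $C^2$ hypersurface, with the mean curvature vector of that hypersurface. So $|h|=|\kappa|$ a.e.\ on $\pa E\cap\Omega$, and (c) gives the result.
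\end{proof}

\end{document}
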